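\documentclass[12pt]{amsart}
\usepackage{amssymb,bm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\FF}{\mathbb F}\newcommand{\Fq}{\mathbb F_q}
\newcommand{\CC}{\mathbb C}\newcommand{\UU}{\mathbb U}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}\newcommand{\oK}{\overline K}
\newcommand{\oZ}{\overline{\mathcal Z}}\newcommand{\oL}{\overline{\mathcal L}}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\fs}{\mathfrak s}\newcommand{\fm}{\mathfrak m}
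\newcommand{\fn}{\mathfrak n}\newcommand{\fa}{\mathfrak a}\newcommand{\fA}{\mathfrak A}
\newcommand{\bT}{\mathbf T}\newcommand{\bU}{\mathbf U}
\newcommand{\ba}{\mathbf a}\newcommand{\bp}{\mathbf p}\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}\newcommand{\bx}{\mathbf x}\newcommand{\bz}{\bm\zeta}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\Li}{Li}\DeclareMathOperator{\wt}{wt}

\title[Multiple zeta values over global function fields]{Algebraic and differential relations among $v$-adic multiple zeta values over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chang, Chen and Mishiba proved that the $v$-adic multiple zeta values (MZV's) of $\Fq[\theta]$ satisfy all algebraic relations of the $\infty$-adic ones. We construct $v$-adic MZV's for every global function field and every choice of the place $\infty$, and prove their theorem in this generality. We extend it from algebraic relations to relations involving hyperderivatives of any order. We also prove the converse: the only further relations are those generated by the vanishing of $\zeta_A(q-1)_v$ and its hyperderivatives. The case of $\Fq[\theta]$ without derivatives is the conjecture of Chang, Chen and Mishiba.
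\end{abstract}

\maketitle

\section{Introduction}

\subsection{Classical conjecture}
An \emph{index} is a tuple $\fs=(s_1,\dots,s_r)$ of positive integers, and its weight is $\wt(\fs)=s_1+\dots+s_r$. If $s_1>1$, the real multiple zeta value (MZV)
\[ \zeta(\fs)=\sum_{n_1>\dots>n_r\ge1}n_1^{-s_1}\cdots n_r^{-s_r} \]
has a $p$-adic companion $\zeta_p(\fs)$, constructed by Furusho \cite{F04}. The real and $p$-adic period conjectures for mixed Tate motives lead to the following expectation.

\begin{conjecture}
The rule $\zeta(\fs)\mapsto\zeta_p(\fs)$ defines a homomorphism on the $\mathbb Q$-algebra of real MZV's, and its kernel is generated by $\zeta(2)$.
\end{conjecture}

Even the existence of this homomorphism is open. We shall prove the analogue of the whole conjecture, with a differential refinement, over every global function field.

\subsection{The main result}
Let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over $\Fq$, with function field $K$. Fix a closed point $\infty$ of any degree $\delta$, and let $A$ be the ring of functions regular away from $\infty$. Put $\deg a=-\delta\ord_\infty a$. Fix a sign function, that is, a homomorphism $\sgn\colon K_\infty^\times\to\FF_{q^\delta}^\times$ which is the identity on $\FF_{q^\delta}^\times$. We call $a$ \emph{monic} if $\sgn a$ belongs to a fixed set of representatives of $\FF_{q^\delta}^\times/\Fq^\times$ containing $1$. Put
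\[ Z_A(\fs;T):=\sum_{\substack{a_1,\dots,a_r\in A\text{ monic}\\ \deg a_1>\dots>\deg a_r}}\frac{T^{\deg a_1}}{a_1^{s_1}\cdots a_r^{s_r}}\in K[\![T]\!]. \]
Following Thakur \cite{T04}, the $\infty$-adic MZV is $\zeta_A(\fs):=Z_A(\fs;1)\in K_\infty$.

Let $v\neq\infty$ be a place of $K$. For $A=\Fq[\theta]$, Chang and Mishiba \cite{CM21} defined $v$-adic MZV's by means of logarithms of $t$-modules, and showed that these satisfy the linear relations of the $\infty$-adic MZV's. Chang, Chen and Mishiba extended this to algebraic relations \cite[Thms.~1.2.2, 1.2.3]{CCM22}. They conjectured that the kernel of the resulting homomorphism is generated by $\zeta_A(q-1)$ \cite[Conj.~5.4.1]{CCM22}.

Later, Chen \cite{Ch23} (for $\deg v=1$) and Tsui \cite{Ts26} (for all $v$) proved that the $v$-adic MZV's form an algebra graded by weight. Tsui records an independent proof by Adam and Estienne which uses Mahler's method. Matsuzuki \cite{Ma26} compared the $v$-adic and $\infty$-adic transcendence degrees of Carlitz multiple polylogarithms when $\deg v=1$. All these results concern $\Fq[\theta]$, and none concerns derivatives.

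Our first theorem provides a definition of $v$-adic MZV's for every $A$.

\begin{theorem}\label{T:def}
The series $Z_A(\fs;T)$ extends to a meromorphic function on $\CC_v$ whose poles lie in $|T|_v<1$. Its value $\zeta_A(\fs)_v$ at $T=1$ belongs to $K_v$. For $A=\Fq[\theta]$ with the usual sign, this value is the $v$-adic MZV of Chang and Mishiba.
\end{theorem}

Fix a separating element $\theta\in K$. The hyperderivatives $\partial^i$ with respect to $\theta$ act on $K_\infty$ and on $K_v$ (see Sec.~\ref{S:hyper}). For $m\ge0$, let
\[ \oZ^{(m)}:=\oK\bigl[\partial^i\zeta_A(\fs)\bigr]\subset\CC_\infty,\qquad
\oZ_v^{(m)}:=\oK\bigl[\partial^i\zeta_A(\fs)_v\bigr]\subset\CC_v, \]
where $0\le i\le m$ and $\fs$ runs over all indices. We omit the superscript when $m=0$. The main theorem is the following.

\begin{theorem}\label{T:main}
For every $X$, $\infty$, $v$ and $m$, there is a $\oK$-algebra homomorphism
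\[ \phi_v\colon\oZ^{(m)}\twoheadrightarrow\oZ_v^{(m)},\qquad
\partial^i\zeta_A(\fs)\longmapsto\partial^i\zeta_A(\fs)_v . \]
Its kernel is generated by the elements $\partial^i\zeta_A(q-1)$, $0\le i\le m$. In particular,
\[ \oZ/(\zeta_A(q-1))\cong\oZ_v . \]
\end{theorem}

Thus the algebraic and hyperdifferential relations among the $v$-adic MZV's do not depend on $v$. The proof does not use the main theorem of \cite{CCM22}.

The method also allows characters and sums over nonprincipal ideals. Call a $\oK$-valued function $\psi$ on the nonzero ideals of $A$ a \emph{Hecke function of weight} $s\ge1$ if, for some nonzero ideal $\fn$, it is supported on the ideals $\fa$ prime to $\fn$, and for such $\fa$
\[ \psi(a\fa)=a^{-s}\psi(\fa)\qquad(0\ne a\in1+\fn\fa^{-1},\ \sgn a=1). \]
The summands of Goss's abelian $L$-series at positive integers are of this kind. Put
\[ Z(\psi_1,\dots,\psi_r;T):=\sum_{\deg\fa_1>\dots>\deg\fa_r}\psi_1(\fa_1)\cdots\psi_r(\fa_r)\,T^{\deg\fa_1}, \]
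and let $\tilde\pi\in\CC_\infty$ be a $(q-1)$-th root of $\zeta_A(q-1)$.

\begin{theorem}\label{T:Hecke}
These series extend meromorphically to $\CC_v$, without pole at $T=1$. Let $\oL$ and $\oL_v$ be the $\oK$-algebras generated by their $\infty$-adic and $v$-adic values at $T=1$. Sending each $\infty$-adic value to the corresponding $v$-adic value gives an isomorphism $\oL[\tilde\pi]/(\tilde\pi)\cong\oL_v$.
\end{theorem}

This includes Thakur's interpolated $v$-adic MZV's \cite[\S5.10]{T04} at positive integers. For these, $\psi(aA)=a^{-s}$ when $a$ is monic and prime to $v$, and $\psi$ vanishes on the other ideals. Finally, we extend the grading theorem of Chen and Tsui to all $A$.

\begin{theorem}\label{T:graded}
The algebra $\oZ_v$ is graded by weight. In particular, every nonzero $\zeta_A(\fs)_v$ is transcendental over $K$.
\end{theorem}

\subsection{Ideas of the proof}
We work with truncated sums, which lie in $K$ and are the same at all places.
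\begin{enumerate}
\item A residue computation shows that the truncated sums satisfy a Frobenius difference equation over a covering of $X$.
\item At each of $\infty$ and $v$, this equation has a convergent local solution. The MZV's at that place are the constants which relate the local solution to the truncated sums.
\item An auxiliary polynomial shows that the loci of these constants are governed by a single algebraic group $G$.
\item At $v$, the Frobenius supplies a torus in $G$ which contracts the MZV coordinates. This identifies $\phi_v$ with reduction modulo $\tilde\pi$. The monodromy at $\infty$ then allows us to replace $\tilde\pi$ by $\tilde\pi^{q-1}$.
\end{enumerate}

Several ingredients are adapted from earlier work. Shtuka functions and generalized Jacobians were applied to such sums by Thakur, Anderson and Green--Papanikolas \cite{T04,An06,GP18}. Mahler's method was brought to this subject by Denis \cite{De06}. The auxiliary polynomial, and its use with the ideal of an orbit, follow Adamczewski and Faverjon \cite{AF23}. The group $G$ is a difference Galois group in the spirit of \cite{PS97}, and Matsuzuki \cite{Ma26} also compares two places through difference Galois theory. The final decomposition imitates the one for mixed Tate motives in \cite{DG05}.

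\subsection{Organization of this paper}
Sec.~\ref{S:prelim} introduces admissible sequences, and Sec.~\ref{S:power} shows that power sums on any curve are admissible. In Sec.~\ref{S:key} we factor the truncated sums at a place and deduce Theorem~\ref{T:def}. The other theorems are proved in Sec.~\ref{S:main}.

\section{Preliminaries}\label{S:prelim}

\subsection{Notations}
The place $v$ is fixed from now on, and $w$ denotes $\infty$ or $v$.

\medskip
\begin{tabular}{lcl}
$p$&$=$&the characteristic of $K$.\\
$K_w$&$=$&the completion of $K$ at $w$.\\
$\CC_w$&$=$&the completion of an algebraic closure of $K_w$.\\
$\oK$&$=$&an algebraic closure of $K$, embedded in $\CC_\infty$ and in $\CC_v$.\\
$A_{<d}$&$=$&the space of $a\in A$ with $\deg a<d$, including $0$.\\
$\xi$&$=$&the tautological point of $X(K)$.\\
$(\cdot)^{(j)}$&$=$&the twist raising coefficients to the $q^j$-th power.
\end{tabular}
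\medskip

Thus $a(\xi^{(j)})=a^{q^j}$ for $a\in K$ regarded as a function on $X$. Varieties and algebraic groups are reduced. If a point of a $\oK$-variety has coordinates in an extension field, its \emph{locus} is the smallest closed $\oK$-subvariety containing it. The locus is irreducible, and the point is said to be generic on it.

\subsection{Hyperderivatives}\label{S:hyper}
Fix $m\ge0$. The element $\theta$ is a $p$-basis of every separable algebraic extension of $K$ or $K_w$. So an element of such a field is uniquely of the form $b=\sum_{0\le j<p^m}b_j^{p^m}\theta^j$, and the hyperderivatives are given by
\[ \cD b=\sum_{i=0}^m(\partial^ib)\,\epsilon^i:=\sum_j b_j^{p^m}(\theta+\epsilon)^j \pmod{\epsilon^{m+1}}. \]
The map $\cD$ is a ring homomorphism which fixes $p^m$-th powers. On each finite separable extension of $K_w$ we have $|\partial^ib|_w\le C|b|_w$, since $\partial^i$ is linear over a complete subfield of finite index.

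\subsection{Admissible sequences}
For large $d$ divisible by $\delta$, let $x(d)$ be the sum of $1/a$ over the $a\in A$ of degree $d$ and sign $1$.

\begin{lemma}\label{L:x}
For such $d$ we have $x(d)\ne0$, and
\[ \ord_\infty x(d)=\frac{q^{d+1-g}}{q^\delta-1}+O(1),\qquad \ord_v x(d)=-\frac{d}{\deg v}+O(1). \]
\end{lemma}

\begin{proof}
The sum runs over a coset $a_0+A_{<d}$. The polynomial $\prod_{b\in A_{<d}}(U+b)$ is additive, and its logarithmic derivative at $a_0$ gives
\[ x(d)=\prod_{0\ne b\in A_{<d}}b\Big/\prod_{a\in a_0+A_{<d}}a . \]
Counting elements by degree yields $\ord_\infty x(d)=\sum_{0\le j<d/\delta}\#H^0(X,j\infty)$. The first formula now follows from Riemann--Roch. Writing $v$ also for the prime ideal, we have
\[ \ord_vx(d)=\sum_{j\ge1}\Bigl(\#(A_{<d}\cap v^j)-1-\#\bigl((a_0+A_{<d})\cap v^j\bigr)\Bigr). \]
The $j$-th term is $-1$ if $j\deg v\le d-\delta-2g+1$, because $A_{<d}\to A/v^j$ is then onto. It is $0$ if $j\deg v>d$. The remaining terms are bounded in number and in size.
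\end{proof}

A \emph{level} is a pair $(L,N)$, where $L\subset\oK$ is finite and separable over $K$, $N$ is a positive multiple of $\delta$, and the constant field of $L$ is contained in $\FF_Q$, with $Q:=q^N$. Take the smooth projective curve with function field $L$, and let $Y$ be its base change from that constant field to $\oK$. Put $\cF:=\oK(Y)$, and let $L(Y)\subset\cF$ be the subfield of functions defined over $L$. The embeddings $b\mapsto b^{Q^n}$ of $L$ in $\oK$ give distinct $L$-rational points $y_n$ of $Y$. The $Q$-Frobenius morphism of $Y$ sends $y_n$ to $y_{n+1}$.

A sequence $(u_n)$ in $\oK$ is \emph{rational} if $u_n=R(y_n)$ for some $R\in\cF$ and all large $n$. Equivalently, it is eventually a quotient of finite sums $\sum_i a_ib_i^{Q^n}$ with $a_i\in\oK$ and $b_i\in L$. If all $u_n$ lie in $L$, then $R\in L(Y)$, as one sees by expanding $R$ in an $L$-basis of $\oK$. We put
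\[ x_n:=x(Nn+N). \]

\begin{definition}
A sequence $(S_d)_{d\ge0}$ in $K$ is \emph{admissible of weight} $s\ge1$ if $|S_d|_v\le C^{d+1}$ for some $C$, and if at some level the sequences
\[ n\mapsto x_{n+1}/x_n\qquad\text{and}\qquad n\mapsto S_{Nn+i}/x_n^s\quad(\text{for each } i\ge N) \]
are rational.
\end{definition}

The condition persists when $L$ is enlarged and $N$ is replaced by a multiple. It follows that admissibility is preserved by sums of sequences of the same weight and by shifts of $d$. It is unaffected by changing finitely many terms.

\section{Power sums on an arbitrary curve}\label{S:power}

\subsection{The crucial result}
The next theorem takes the place of the Anderson--Thakur interpolation of power sums \cite{AT90}. It refers to the following condition on $L$:
\begin{equation}\label{E:ram}
\text{the ramification indices of $L/K$ above $\infty$ divide }(q^\delta-1)/(q-1).
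\end{equation}

\begin{theorem}\label{T:power}
Let $I$ be a nonzero fractional ideal of $A$, let $\beta\in K$ and $\sigma\in\FF_{q^\delta}^\times$, and put $\cC_d:=\{a\in\beta+I:\deg a=d,\ \sgn a=\sigma\}$.
\begin{enumerate}
\item For each $s\ge1$, the sequence $S_d:=\sum_{a\in\cC_d}a^{-s}$ is admissible of weight $s$.
\item There is a field $L_0$ satisfying \eqref{E:ram} such that, whenever $\beta=0$, the level can be taken of the form $(L_0,N)$.
\item At some level $(L_0,N)$ the following sequence is rational:
\[ n\longmapsto x_n^{1-q}\sum_{a\in A_{<Nn+N}\text{ monic}}a^{1-q}. \]
\end{enumerate}
\end{theorem}

We first construct a shtuka function with level structure.

\begin{lemma}\label{L:shtuka}
Let $\fm\ge\infty$ be a divisor on $X$, and let $D_1$ be a divisor of degree one prime to $\fm$. There are a finite separable extension $L/K$, a divisor $V$ on $X_L$ prime to $\fm$, and a function $f$ on $X_L$ such that
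\[ f\equiv1\pmod\fm,\qquad \dv f=\xi-D_1+V^{(1)}-V. \]
If $\fm=\infty$, then $L$ can be chosen to satisfy \eqref{E:ram}.
\end{lemma}

\begin{proof}
Let $J_\fm$ be the generalized Jacobian, which classifies line bundles of degree zero trivialized along $\fm$. By Lang's theorem, $P\mapsto P-P^{(1)}$ is an \'etale Galois covering of $J_\fm$ with group $J_\fm(\Fq)$ \cite[Ch.~V, VI]{Se88}. Let $L$ be the field of definition of a preimage of the class of $\xi-D_1$, and let $V$ represent this preimage. This gives $f$.

The image of $V$ in the ordinary Jacobian $J$ generates an everywhere unramified subextension $H/K$. The group $\mathrm{Gal}(L/H)$ embeds in the kernel of $J_\fm(\Fq)\to J(\Fq)$. For $\fm=\infty$ this kernel is $\FF_{q^\delta}^\times/\Fq^\times$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:power}}
The product formula gives $\ord_va\le d/\deg v+O(1)$ for $a\in\cC_d$. This proves the bound on $|S_d|_v$.

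Choose a nonzero ideal $\fn$ with $\fn\beta\subset I$, taking $\fn=A$ if $\beta=0$. Let $\fm$ be the sum of $\infty$ and the divisor of $\fn$. A curve over a finite field has a divisor $D_1$ of degree one, which we move away from $\fm$. Take $L,V,f$ from Lemma~\ref{L:shtuka}, and let $L_0$ be the field obtained for $\fm=\infty$.

For sufficiently divisible $N$, there is $h\in K^\times$ with
\[ \dv h=ND_1-(N/\delta)\infty,\qquad h\equiv1\pmod\fn,\qquad\sgn h=1. \]
By Riemann--Roch we may also assume that, for $d\ge N$ divisible by $\delta$, the set $\cC_d$ is nonempty and its $\Fq$-span has dimension $d$ plus a constant. We assume the same for the triple $(A,0,1)$ in place of $(I,\beta,\sigma)$. Put $f_n:=h^nff^{(1)}\cdots f^{(Nn-1)}$, so that
\[ \dv f_n=\sum_{0\le j<Nn}\xi^{(j)}-(Nn/\delta)\infty+V^{(Nn)}-V . \]

\smallskip\noindent\emph{Step 1: an additive polynomial.}
Fix $i\ge N$. We may assume $\delta\mid i$, since otherwise $S_{Nn+i}=0$. Changing $\beta$ modulo $I$, we may assume $\beta\in\cC_i$.

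Let $H_n$ be the $\Fq$-span of $\cC_{Nn+i}$. Its dimension is $Nn+k$, with $k\ge1$ independent of $n$. There is a linear form $\varphi_n\colon H_n\to\Fq$ with $\cC_{Nn+i}=\varphi_n^{-1}(1)$. By Moore's determinant, the evaluations at $\xi^{(j)}$, $0\le j<Nn+k$, form a basis of the dual of $H_n\otimes\oK$. So a unique polynomial
\[ P_n(U)=\sum_{0\le j<Nn+k}c_{j,n}U^{q^j} \]
agrees with $\varphi_n$ on $H_n$. Comparing degrees gives $1-P_n(U)=\prod_{a\in\cC_{Nn+i}}(1-U/a)$, and hence
\begin{equation}\label{E:gen}
\sum_{s\ge1}\Bigl(\sum_{a\in\cC_{Nn+i}}a^{-s}\Bigr)U^s=\frac{c_{0,n}U}{1-P_n(U)} .
\end{equation}

\smallskip\noindent\emph{Step 2: the $c_{j,n}$ as residues.}
Let $D$ be the divisor on $X$ which has multiplicity $i/\delta$ at $\infty$ and satisfies $H^0(X\smallsetminus\infty,D)=\fn^{-1}I$. Write $a\equiv a'$ if $a-a'$ is a section of $\mathcal O(D-\fm)$ near $\fm$. Then $\beta\not\equiv0$. The space $H_n\otimes\oK$ consists of the $a\in H^0(X_{\oK},D+(Nn/\delta)\infty)$ such that $a/h^n\equiv t\beta$ for a scalar $t$, and then $t=\varphi_n(a)$. Here $h^n$ may be replaced by $f_n$, because $f\equiv1\pmod\fm$.

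Put $E:=V-\sum_{0\le j<k}\xi^{(j)}$ and
\begin{equation}\label{E:Dn}
D_n:=D-V+E^{(Nn)}=D+(Nn/\delta)\infty-\sum_{0\le j<Nn+k}\xi^{(j)}+\dv f_n .
\end{equation}
The field $L$ embeds in $\cF$ in two ways: as constants, and as functions on $Y$. Transport $V$ to $X_\cF$ by the first embedding and $E$ by the second, and call the latter divisor $\mathbf E$. Then $\mathbf D:=D-V+\mathbf E$ specializes at $y_n$ to $D_n$. Any given divisor inequality, congruence or residue on $X_\cF$ specializes correctly at all but finitely many points of $Y$.

No section of $\mathcal O(\mathbf D)$ is $\equiv\beta$. Otherwise, let $b_n$ be its specialization for a large $n$. By \eqref{E:Dn}, $b_nf_n$ would be a nonzero element of $H_n\otimes\oK$ vanishing at $\xi^{(j)}$ for all $0\le j<Nn+k$, contrary to Step 1.

So the class of $\beta$ in $\mathcal O(\mathbf D)/\mathcal O(\mathbf D-\fm)$ has nonzero image in $H^1(X_\cF,\mathbf D-\fm)$. By Serre duality there is a differential $\eta$ on $X_\cF$ with
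\[ \dv\eta\ge\mathbf D-\fm,\qquad\sum_{P\in\fm}\Res_P(\beta\eta)=-1 . \]
Let $\eta_n$ be its specialization, for large $n$. If $a\in H_n$, then \eqref{E:Dn} gives
\[ \dv(a\eta_n/f_n)\ge-\fm-\sum_{0\le j<Nn+k}\xi^{(j)}, \]
and the residues of $a\eta_n/f_n$ along $\fm$ add up to $-\varphi_n(a)$. Also $\eta_n/f_n$ has at most simple poles at these $\xi^{(j)}$. The residue theorem and the uniqueness of $P_n$ therefore give
\[ c_{j,n}=\Res_{\xi^{(j)}}(\eta_n/f_n). \]

\smallskip\noindent\emph{Step 3: rationality.}
Choose $l_0\ge0$ such that $f^{(l)}$ is a unit at $\xi$ for all $l\ge l_0$. Put $\lambda_n:=h^n\prod_{l_0\le l<Nn}f^{(l)}(\xi)\in L^\times$. Since $f^{(l)}(\xi)^{q^j}=f^{(l+j)}(\xi^{(j)})$, we have, for fixed $j$ and large $n$,
\[ \lambda_n^{q^j}c_{j,n}=\Res_{\xi^{(j)}}\Biggl(\frac{\prod_{0\le l<j}f^{(Nn+l)}}{\prod_{0\le l<l_0+j}f^{(l)}}\;\eta_n\Biggr). \]
The right side is the specialization of the residue of one differential on $X_\cF$. So it is a rational sequence. By \eqref{E:gen}, $\lambda_n^sS_{Nn+i}$ is rational for every $s$ and every $i\ge N$.

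The argument applies to $(A,0,1)$ with the same $\fn$ and the same $\lambda_n$. Taking $s=1$ and $i=N,2N$ shows that $\lambda_nx_n$ and $\lambda_nx_{n+1}$ are rational, and they are nonzero by Lemma~\ref{L:x}. This proves (1) and (2).

For $(A,0,1)$ and $i=N$ we have $P_n(U)=c_{0,n}U\prod_a\bigl(1-(U/a)^{q-1}\bigr)$, where $a$ runs over the monic elements of $A_{<Nn+N}$. So the sum in (3) equals $-c_{1,n}/c_{0,n}$, which proves (3). \qed

\section{The key identity}\label{S:key}

\subsection{Factorization at a place}\label{S:fact}
Fix finitely many admissible sequences $S^j$, of weights $s_j$, and attach to each a letter $\mathsf e_j$ of weight $s_j$. For a word $W=\mathsf e_{j_1}\cdots\mathsf e_{j_r}$ put
\[ Z_W(T):=\sum_{d_1>\dots>d_r\ge0}S^{j_1}_{d_1}\cdots S^{j_r}_{d_r}\,T^{d_1}. \]
Fix a finite set $\mathcal I$ of nonempty words which is closed under taking nonempty blocks of consecutive letters. For a commutative ring $R$, let $\UU(R)$ be the group of sums $u=1+\sum_{W\in\mathcal I}u_WW$ with $u_W\in R$. The product is concatenation, nonempty words outside $\mathcal I$ being set equal to zero. Each $\lambda\in R$ defines an endomorphism
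\[ \lambda\cdot u:=1+\sum_W\lambda^{\wt(W)}u_WW . \]
Put
\[ M(d):=\Bigl(1+\sum_jS^j_{d-1}\mathsf e_j\Bigr)\cdots\Bigl(1+\sum_jS^j_0\mathsf e_j\Bigr)\in\UU(K),\qquad M_n:=M(Nn+N). \]
The coefficient $M(d)_W$ is the sum of the coefficients of $Z_W$ in degrees less than $d$.

Choose a level which serves for all $S^j$ and for Theorem~\ref{T:power}(3). After a constant field extension, which preserves \eqref{E:ram}, the places of $L$ induced by $\CC_\infty$ and $\CC_v$ have degree one. By admissibility there are $\alpha\in L(Y)^\times$ and $B_i\in\UU(L(Y))$, for $i\ge N$, such that for large $n$
\begin{equation}\label{E:rec}
x_{n+1}=\alpha(y_n)x_n,\qquad M(Nn+i)=\bigl(x_n\cdot B_i(y_n)\bigr)M_n .
\end{equation}

Let $\varpi\in L$ be a uniformizer at $w$. Choose $z_0\in K^\sep$ with $z_0^{Q-1}=\varpi$, and put $z_n:=z_0^{Q^n}$. Let $\cK_w$ be the field of Laurent series in $z$ which have coefficients in some finite extension of $K$ and converge $w$-adically on some punctured disc about $0$. Expand functions on $Y$ at the point $w$, and write $z^{Q-1}$ for the local parameter $\varpi$. This embeds $\cF$ in $\cK_w$, and $R(y_n)=R(z_n)$ for $R\in\cF$ and large $n$.

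\begin{theorem}\label{T:key}
If $w=\infty$, assume that all $S^j_d$ tend to $0$ in $K_\infty$. There are $c_w\in L^\times$, $\pi_w\in(K_w^\sep)^\times$ and $\bz_w\in\UU(K_w^\sep)$, and there are $\Omega\in\cK_w^\times$ and $F\in\UU(\cK_w)$ with coefficients in $L$, such that for large $n$
\begin{equation}\label{E:key}
x_n=\pi_wc_w^n\,\Omega(z_n),\qquad M_n=\bigl((\pi_wc_w^n)\cdot F(z_n)\bigr)\,\bz_w .
\end{equation}
They have the following properties.
\begin{enumerate}
\item We have $|c_v|_v>1$. Each $Z_W$ extends meromorphically to $\CC_v$, with poles only in $|T|_v<1$. Its value at $1$ is $(\bz_v)_W$ and lies in $K_v$. If the series $Z_W(1)$ converges in $K_v$, this value is its sum.
\item We have $c_\infty^{q-1}=1$, $\zeta_A(q-1)\in L^\times\pi_\infty^{q-1}$, and $(\bz_\infty)_W=Z_W(1)$ in $K_\infty$.
\item Let $w=\infty$ and assume \eqref{E:ram}. For each $\nu\in\Fq^\times$ there is $\rho\in\FF_Q^\times$ with $\Omega(\rho z)=\nu\Omega(z)$ and $F(\rho z)=\nu\cdot F(z)$.
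\end{enumerate}
\end{theorem}

\begin{proof}
We drop the subscript $w$. Write $\alpha=cz^{(Q-1)\kappa}\alpha_1(z)$ with $\kappa\in\mathbb Z$ and $\alpha_1(0)=1$. Put
\[ \Omega(z):=z^\kappa\prod_{l\ge0}\alpha_1(z^{Q^l})^{-1}. \]
Then $c\,\Omega(z^Q)=\alpha(z)\Omega(z)$. So $x_n/(c^n\Omega(z_n))$ is eventually a constant $\pi$. Put $\widetilde B_i:=\Omega\cdot B_i$, so that
\[ \widetilde B_i(z_n)=(\pi c^n)^{-1}\cdot\bigl(M(Nn+i)M_n^{-1}\bigr). \]

Let $w=v$. Lemma~\ref{L:x} forces $\kappa=0$ and $|c|_v>1$. The coefficients of $\widetilde B_i(z_n)$ grow at most exponentially in $n$, so $\widetilde B_i$ has no pole at $z=0$.

Let $w=\infty$. By Theorem~\ref{T:power}(3), there is $R\in L(Y)$ such that $R(z_n)x_n^{q-1}$ tends to $\zeta_A(q-1)$, which is a $1$-unit. If $bz^l$ is the leading term of $R\Omega^{q-1}$, then $b\pi^{q-1}c^{(q-1)n}z_n^l$ has the same nonzero limit. Hence $l=0$, $c^{q-1}=1$ and $\zeta_A(q-1)=b\pi^{q-1}$. Now $\widetilde B_i(z_n)\to1$, so $\widetilde B_i$ has no pole at $0$ and $\widetilde B_i(0)=1$.

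In both cases we solve
\begin{equation}\label{E:F}
c\cdot F(z^Q)=\widetilde B_{2N}(z)F(z)
\end{equation}
in convergent power series, by induction on the length of words. For a word $W$ of weight $j$, the equation reads $c^jF_W(z^Q)-F_W(z)=b(z)$, where the series $b$ is already known. We take
\[ F_W(z):=\frac{b(0)}{c^j-1}-\sum_{l\ge0}c^{jl}\bigl(b(z^{Q^l})-b(0)\bigr), \]
which converges on a small disc. If $w=\infty$, then $b(0)=0$ and the first term is omitted. In that case $F$ is the unique power series solution with $F(0)=1$.

By \eqref{E:rec} and \eqref{E:F}, the element $((\pi c^n)\cdot F(z_n))^{-1}M_n$ is eventually a constant $\bz$. This proves \eqref{E:key}. For $w=\infty$, letting $n\to\infty$ completes the proof of (2).

Let $w=v$ and $N\le i<2N$. We have $M(Nn+i)=\bigl((\pi c^n)\cdot(\widetilde B_iF)(z_n)\bigr)\bz$. So there are constants $b_{ij}$ and $C$ with
\[ M(Nn+i)_W=\bz_W+\sum_{j=1}^{\wt(W)}b_{ij}c^{jn}+O(C^n|z_n|_v). \]
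It follows that
\[ \frac{T\,Z_W(T)}{1-T}=\sum_dM(d)_WT^d=\frac{\bz_W}{1-T}+\sum_{i,j}\frac{b_{ij}T^i}{1-c^jT^N}+(\text{an entire function}). \]
This gives the continuation, the position of the poles and the value at $1$. The norm of $\prod_j(1-c^jT^N)$ from $K_v(c)$ to $K_v$ does not vanish at $1$, and its product with $Z_W$ is an entire series over $K_v$. The rest of (1) follows.

For (3), let $e_\infty$ be the ramification index of $L$ at $\infty$. Lemma~\ref{L:x} and \eqref{E:key} give
\[ \kappa=q^{1-g}Q\cdot\frac{e_\infty(Q-1)}{q^\delta-1}. \]
By \eqref{E:ram}, the integer $\kappa$ is a power of $p$ times a divisor of $(Q-1)/(q-1)$. So $\nu=\rho^\kappa$ for some $\rho\in\FF_Q^\times$. The substitution $z\mapsto\rho z$ fixes $\cF$. It therefore sends $\Omega$ to $\nu\Omega$ and $\widetilde B_{2N}$ to $\nu\cdot\widetilde B_{2N}$. By uniqueness it sends $F$ to $\nu\cdot F$.
\end{proof}

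\subsection{Proof of Theorem~\ref{T:def}}\label{S:CM}
The sum of $a^{-s}$ over the monic $a\in A$ of degree $d$ is admissible by Theorem~\ref{T:power}. So the first two assertions follow from Theorem~\ref{T:key}(1).

Let $A=\Fq[\theta]$ and $\ell_d:=\prod_{j=1}^d(\theta-\theta^{q^j})$. Carlitz's formula says that $x(d)=1/\ell_d$. Hence $u^{q^d}/\ell_d^s$ is admissible of weight $s$ whenever $u\in K$ and $|u|_v\le1$. For $\bu\in A^r$ put
\[ \Li^\star_\fs(\bu;T):=\sum_{d_1\ge\dots\ge d_r\ge0}\frac{u_1^{q^{d_1}}\cdots u_r^{q^{d_r}}}{\ell_{d_1}^{s_1}\cdots\ell_{d_r}^{s_r}}\,T^{d_1}. \]
Chang and Mishiba write $\zeta_A(\fs)$ as a $K$-linear combination of values $\Li^\star_{\fs'}(\bu;1)$ at integral points \cite[Thm.~5.2.5]{CM21}. Their $v$-adic MZV is the same combination of values $\Li^\star_{\fs'}(\bu)_v$. The formula is obtained by inserting the Anderson--Thakur expression for each power sum and applying inclusion--exclusion to the inequalities between the $d_i$. Neither step changes $d_1$, so the formula remains true with $T^{d_1}$ inserted. It thus suffices to show that the continuation of $\Li^\star_\fs(\bu;T)$ takes the value $\Li^\star_\fs(\bu)_v$ at $1$.

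We recall the definition of the latter from \cite[\S\S2.2, 2.3]{CCM22}. To the reversals $(s'_i)$ and $(u'_i)$ of $\fs$ and $\bu$ one attaches a $t$-module over $A$, with $[t]=E_0+E_1\tau$. Its coordinates are indexed by the pairs $(k,j)$ with $1\le k\le r$ and $1\le j\le n_k:=s'_k+\dots+s'_r$. Row $(1,n_1)$ of $E_0-\theta$ is zero. By \cite[Prop.~4.1.1]{CCM22}, row $(1,n_1)$ of the coefficient of $\tau^d$ in the logarithm is the vector $\mathbf y_d$ with entries
\[ (-1)^{k-1}\frac{(\theta-\theta^{q^d})^{n_k-j}}{\ell_d^{n_k}}\sum_{0\le d_1\le\dots\le d_{k-1}<d}\ \prod_{i<k}\frac{(u'_i)^{q^{d_i}}}{\ell_{d_i}^{s'_i}} . \]
Put $\Lambda(\bx;T):=\sum_d\mathbf y_d\bx^{(d)}T^d$. Let $\bv$ be the point with entries $(-1)^{r-k}u'_k\cdots u'_r$ at $(k,n_k)$ and $0$ elsewhere. Substitution gives $\Lambda(\bv;T)=(-1)^{r-1}\Li^\star_\fs(\bu;T)$. The definition is
\[ \Li^\star_\fs(\bu)_v:=(-1)^{r-1}a(\theta)^{-1}\Lambda([a]\bv;1), \]
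where $0\ne a\in\Fq[t]$ is chosen with $\|[a]\bv\|_v<1$, so that the series converges.

For any $\bx$ with entries in $A$, the series $\Lambda(\bx;T)$ is a $K$-linear combination of series $Z_W$ built from sequences $u^{q^d}/\ell_d^s$ with $u\in A$. So its continuation has a value $\Lambda_v(\bx)$ at $1$, which is $\Fq$-linear in $\bx$. Comparing coefficients in $\log\circ[t]=E_0\circ\log$ gives
\[ \Lambda(E_0\bx;T)+T\Lambda(E_1\bx^{(1)};T)=\theta\Lambda(\bx;T). \]
Hence $\Lambda_v([t]\bx)=\theta\Lambda_v(\bx)$. Therefore $\Lambda_v(\bv)=a(\theta)^{-1}\Lambda([a]\bv;1)$, as required. \qed

\section{Main theorem and proof}\label{S:main}

\subsection{An auxiliary polynomial}
For a tuple or matrix $\bu$ over a global field, let $\hgt(\bu)=\sum\log\max(1,\|\bu\|)$ be its height, the sum being over all places. The following lemma, modelled on \cite{AF23}, is the only transcendence input.

\begin{lemma}\label{L:aux}
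Let $\bu_n\in K^k$ satisfy $\hgt(\bu_n)=O(Q^n)$. Suppose that a nonzero $R\in\cK_w[U_1,\dots,U_k]$ satisfies $R(z_n,\bu_n)=0$ for all large $n$. Then some nonzero element of $\cF[U_1,\dots,U_k]$ has the same property.
\end{lemma}

\begin{proof}
Choose a finite extension $L'/K$ containing $z_0$ and the coefficients of the series in $R$. Let $\mathcal O$ be the ring of convergent power series over $L'$. We may assume that $R\in\mathcal O[U]$ and $R\not\equiv0\pmod z$. Then $R$ is not a zero divisor modulo any $z^t$.

Let $\mathcal P_D\subset\mathcal O[U]$ consist of the polynomials of total degree at most $D$. The quotient $\mathcal P_D/(R\,\mathcal P_{D-\deg R}+z^t\mathcal P_D)$ has dimension
\[ t\left(\binom{D+k}{k}-\binom{D-\deg R+k}{k}\right)\le C_1tD^{k-1} \]
over $L'$. The elements of $L'[z,U]$ of degree at most $D$ in $z$ and at most $D$ in $U$ form a space of dimension greater than $D^{k+1}/k!$. So for $t=\lfloor D^2/(C_1k!)\rfloor$, this space contains a nonzero $P=RP_1+z^tP_2$ with $P_2\in\mathcal P_D$.

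Put $b_n:=P(z_n,\bu_n)\in L'$. For large $n$ we have $b_n=z_n^tP_2(z_n,\bu_n)$, and so
\[ \log|b_n|_w\le(-C_2t+C_3D)Q^n+O(1),\qquad\hgt(b_n)\le C_3DQ^n+O(1). \]
The positive constants $C_i$ do not depend on $D$ or $n$. For $b_n\ne0$ the product formula gives $\log|b_n|_w\ge-C_4\hgt(b_n)$. If $D$ is fixed and large enough, it follows that $b_n=0$ for all large $n$. The polynomial $\prod_{\rho\in\FF_Q^\times}P(\rho z,U)$ has coefficients in $\oK[z^{Q-1}]\subset\cF$, and it has the required property.
\end{proof}

\subsection{One group for both places}
Keep the setting of Sec.~\ref{S:fact}, and assume that all $S^j_d$ tend to $0$ in $K_\infty$. Replacing $N$ by $lN$ replaces $\alpha$ by a product of $l$ of its Frobenius pullbacks, and hence $c_w$ by $c_w^l$. Taking $l=(q-1)p^m$, we may assume that
\[ c_\infty=1,\qquad\cD c_v=c_v . \]
Define algebraic groups by
\[ \bT(R):=(R[\epsilon]/\epsilon^{m+1})^\times,\qquad\bU(R):=\UU(R[\epsilon]/\epsilon^{m+1}),\qquad\Gamma:=\bT\ltimes\bU, \]
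where $tut^{-1}=t\cdot u$. The group $\bT$ is commutative and contains the scalars $\Gm$. Put
\[ \gamma_n:=(\cD x_n)^{-1}\cD M_n\in\Gamma(K),\qquad\bp_w:=(\cD\pi_w)^{-1}\cD\bz_w\in\Gamma(\CC_w). \]

Let $\cD$ act on $L(Y)$, and on Laurent series over $L$, through the coefficients. By Sec.~\ref{S:hyper}, this preserves convergence and commutes with evaluation at $y_n$ or $z_n$ for large $n$. Applying $\cD$ to \eqref{E:rec} and \eqref{E:key}, we get for large $n$
\begin{equation}\label{E:gamma}
\gamma_{n+1}=\Theta(y_n)\gamma_n,\qquad\gamma_n=\Phi_w(z_n)\,c_w^{-n}\,\bp_w,
\end{equation}
where $\Theta:=(\cD\alpha)^{-1}\cD B_{2N}\in\Gamma(L(Y))$ and $\Phi_w:=(\cD\Omega)^{-1}\cD F\in\Gamma(\cK_w)$.

Fix a closed embedding of $\Gamma$ in a special linear group over $\FF_p$. The height of a product of matrices is at most the sum of their heights, and $\hgt(\Theta(y_n))=O(Q^n)$. Hence $\hgt(\gamma_n)=O(Q^n)$.

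Let $\cX_\infty\subset\Gamma$ be the locus of $\bp_\infty$. Let $\cX_v\subset\Gamma$ be the locus of $\lambda\bp_v$, where $\lambda\in\Gm$ is an indeterminate over $\CC_v$. Thus $\Gm\cX_v=\cX_v$.

\begin{proposition}\label{P:coset}
There is a closed subgroup $G\subset\Gamma$ over $\oK$ such that $\cX_w=\ba G^\circ$ for both places $w$ and every $\ba\in\cX_w(\oK)$. If \eqref{E:ram} holds, then $\ba^{-1}\nu\ba\in G$ for all $\ba\in\cX_\infty(\oK)$ and $\nu\in\Fq^\times$.
\end{proposition}

\begin{proof}
\emph{Step 1: the group.}
Let $\cY\subset Y\times\Gamma$ be the Zariski closure of $\{(y_n,\gamma_n):n\ge n_0\}$. We take $n_0$ so large that \eqref{E:gamma} holds for $n\ge n_0$ and that $\cY$ does not change when $n_0$ increases. Each component of $\cY$ then contains infinitely many of these points, so it dominates $Y$. Let
\[ G:=\{\gamma\in\Gamma:\cY\gamma\subset\cY\}. \]
This is a closed submonoid of $\Gamma$, hence a subgroup.

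For $n\ge n_0$ the fibre of $\cY$ over $y_n$ is $\gamma_nG$. It clearly contains this coset. Conversely, suppose that $(y_n,\gamma_n\gamma)\in\cY$. The map $(y,\gamma')\mapsto(\mathrm{Frob}(y),\Theta(y)\gamma')$ preserves $\cY$ wherever it is defined. So $(y_l,\gamma_l\gamma)\in\cY$ for all $l\ge n$, and hence $\gamma\in G$.

Let $\fA\subset\cF[\Gamma]$ be the ideal of the generic fibre of $\cY$. It consists of the $P$ with $P(y_n,\gamma_n)=0$ for all large $n$. We have $\dim\cF[\Gamma]/\fA=\dim\cY-1\ge\dim G$.

\smallskip\noindent\emph{Step 2: analytic relations.}
We claim that, for $P\in\cK_w[\Gamma]$,
\begin{equation}\label{E:vanish}
P(z_n,\gamma_n)=0\text{ for all large }n\iff P\text{ vanishes on }\Phi_w\cX_w .
\end{equation}
Write $P(z,\Phi_w(z)\gamma)=\sum_lP_l(\gamma)z^l$. The $P_l$ lie in a finite-dimensional subspace of $\oK[\Gamma]$, and the right side of \eqref{E:vanish} says that they all vanish on $\cX_w$. By \eqref{E:gamma} this implies the left side.

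Otherwise, let $l$ be least such that $P_l$ does not vanish on $\cX_w$. Then
\[ P(z_n,\gamma_n)=z_n^l\bigl(P_l(c_w^{-n}\bp_w)+O(C^n|z_n|_w)\bigr). \]
For $w=\infty$, the first term in the bracket is a nonzero constant. For $w=v$, it is a nonzero Laurent polynomial evaluated at $c_v^{-n}$, where $|c_v|_v>1$. In both cases its absolute value is at least $C^{-n}$ for large $n$, if $C$ is large enough. Since $|z_n|_w=|z_0|_w^{Q^n}$, we get $P(z_n,\gamma_n)\ne0$ for large $n$. This proves the claim.

\smallskip\noindent\emph{Step 3: comparison.}
Let $\ba,\ba'\in\cX_w(\oK)$. By \eqref{E:vanish}, the points $\Phi_w\ba$ and $\Phi_w\ba'$ are zeros of $\fA$. Apply this to finitely many equations defining $\cY$ over an affine open subset of $Y$, and put $z=z_n$ with $n$ large. We find that $\Phi_w(z_n)\ba$ and $\Phi_w(z_n)\ba'$ both lie in $\gamma_nG(\CC_w)$. Hence $\ba^{-1}\ba'\in G$. As $\cX_w$ is irreducible, $\cX_w\subset\ba G^\circ$.

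Choose $\dim G$ matrix coordinates which are algebraically independent over $\cF$ modulo $\fA$. By Lemma~\ref{L:aux} and \eqref{E:vanish}, they are algebraically independent over $\cK_w$ on $\Phi_w\cX_w$. So $\dim\cX_w\ge\dim G$, and $\cX_w=\ba G^\circ$.

Finally, assume \eqref{E:ram}. The automorphism $z\mapsto\rho z$ of Theorem~\ref{T:key}(3) fixes $\cF$ and sends $\Phi_\infty$ to $\Phi_\infty\nu^{-1}$. So $\Phi_\infty\nu^{-1}\ba$ is also a zero of $\fA$, and the same specialization gives $\ba^{-1}\nu\ba\in G$.
\end{proof}

\subsection{Proofs of Theorems~\ref{T:main} and~\ref{T:Hecke}}
Both follow from the next statement. In it, $\oK[\cD b]$ means $\oK[\partial^0b,\dots,\partial^mb]$, and $\oK[\cD\bz_w]$ is generated in the same way by all coefficients of $\bz_w$.

\begin{theorem}\label{T:general}
Let $e=1$, or let $e=q-1$ and assume \eqref{E:ram}. Then $\cD\bz_\infty\mapsto\cD\bz_v$ defines an isomorphism
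\[ \oK[\cD\tilde\pi^e,\cD\bz_\infty]\big/\bigl(\partial^i(\tilde\pi^e):0\le i\le m\bigr)\;\cong\;\oK[\cD\bz_v]. \]
Moreover, $\oK[\cD\tilde\pi^e,\cD\bz_\infty]\cong\oK[\cD\tilde\pi^e]\otimes_{\oK}\oK[\cD\bz_v]$.
\end{theorem}

\begin{proof}
By Theorem~\ref{T:key}(2), $\tilde\pi/\pi_\infty\in K^\sep$. By the Leibniz rule we may therefore replace $\tilde\pi$ by $\pi_\infty$. Put $\Pi:=\cD\pi_\infty$.

\smallskip\noindent\emph{The place $v$.}
Choose a $\oK$-point $t_1u_1$ of $\cX_v$, with $t_1\in\bT$ and $u_1\in\bU$. Since $\Gm\cX_v=\cX_v$, the group $G_1:=u_1Gu_1^{-1}$ contains $\Gm$. Put $T_1:=G_1\cap\bT$ and $U_1:=G_1\cap\bU$.

If $tu\in G_1$, then $t(\lambda\cdot u)=\lambda tu\lambda^{-1}\in G_1$ for all $\lambda\in\Gm$. As $G_1$ is closed, we may put $\lambda=0$, and we get $t\in G_1$. Thus $G_1=T_1U_1$. The same curves join each element of $U_1$ to $1$, so $U_1$ is connected and $G_1^\circ=T_1^\circ U_1$. Hence
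\[ \cX_v=t_1T_1^\circ\,\cV,\qquad\text{where }\cV:=U_1u_1\subset\bU . \]
Projecting to $\bU$, we see that $\cV$ is the locus of $\cD\bz_v$. That is, $\oK[\cV]\cong\oK[\cD\bz_v]$.

\smallskip\noindent\emph{The place $\infty$.}
Write a $\oK$-point of $\cX_\infty$ as $bt_0u_1$, with $b\in\bU$ and $t_0\in\bT$. By Proposition~\ref{P:coset},
\[ \cX_\infty=b\,t_0T_1^\circ\,\cV . \]
We claim that the point can be chosen so that $b$ involves only words of weight divisible by $e$. Only $e=q-1$ needs proof.

Let $\nu$ generate $\Fq^\times$. By Proposition~\ref{P:coset}, the element $\nu':=(bt_0)^{-1}\nu(bt_0)$ lies in $G_1$. Its image in $\bT$ is $\nu$, so $\nu'\in\nu U_1$. It is a semisimple element of the connected solvable group $\Gm U_1$, and is therefore conjugate in this group to an element of the maximal torus $\Gm$ \cite[Thm.~10.6]{Bo91}. Thus $\nu'=u_2\nu u_2^{-1}$ with $u_2\in U_1$. Replace the chosen point by $bt_0u_2u_1\in\cX_\infty$. The new $b$ commutes with $\nu$, which proves the claim.

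\smallskip\noindent\emph{Conclusion.}
We have $\bp_\infty=btu$, where $(t,u)$ is generic on $t_0T_1^\circ\times\cV$. Comparing with the definition of $\bp_\infty$ gives $t=\Pi^{-1}$ and
\[ \cD\bz_\infty=(\Pi\cdot b)\,u . \]
By the claim, the coordinates of $\Pi\cdot b$ are polynomials without constant term in the coordinates $\partial^i(\pi_\infty^e)$ of $\Pi^e$. Therefore
\[ \oK[\Pi^e,\cD\bz_\infty]=\oK[\Pi^e,u]=\oK[\Pi^e]\otimes_{\oK}\oK[\cV]. \]
Since $T_1^\circ\supset\Gm$, the locus of $\Pi$ is stable under scalars. So the relations among the $\partial^i(\pi_\infty^e)$ are homogeneous, and the quotient of $\oK[\Pi^e]$ by these elements is $\oK$. Modulo them, $\cD\bz_\infty$ becomes $u$ and the ring becomes $\oK[\cV]\cong\oK[\cD\bz_v]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $r\ge q-1$. Take for $S^1,\dots,S^r$ the monic power sums of weights $1,\dots,r$, and for $\mathcal I$ all nonempty words of length at most $r$. These sequences tend to $0$ in $K_\infty$. By Theorem~\ref{T:power}(2), the level can be chosen to satisfy \eqref{E:ram}. Apply Theorem~\ref{T:general} with $e=q-1$, so that $\tilde\pi^e=\zeta_A(q-1)$. The resulting maps are given by the same rule on generators for all $r$. Taking the union over $r$ proves the theorem.
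\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Hecke}]
There are finitely many narrow ray classes modulo $\fn$. So a Hecke function is a $\oK$-linear combination of Hecke functions $\psi$, each supported on the class of one ideal $\fa$ and satisfying $\psi(\fa)=1$. For such $\psi$, the sum over the ideals of degree $d$ is $\sum_{a\in\cC_{d-\deg\fa}}a^{-s}$, with $(I,\beta,\sigma)=(\fn\fa^{-1},1,1)$. This sequence is admissible by Theorem~\ref{T:power}, and it tends to $0$ in $K_\infty$. Apply Theorem~\ref{T:key}(1) and Theorem~\ref{T:general} with $e=1$ and $m=0$. Then use multilinearity and take the union over all finite families.
\end{proof}

\begin{remark}
For $m=0$, the proof of Theorem~\ref{T:general} shows that $\tilde\pi$ is transcendental, and that the transcendence degree of $\oK[\tilde\pi,\bz_\infty]$ exceeds that of $\oK[\bz_v]$ by exactly one. Applied to the sequences $u^{q^d}/\ell_d^s$ of Sec.~\ref{S:CM}, this removes the hypothesis $\deg v=1$ from \cite[Thm.~1.1]{Ma26}.
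\end{remark}

\subsection{Proof of Theorem~\ref{T:graded}}
Take $m=0$ and the monic power sums $S^s$, as in the proof of Theorem~\ref{T:main}. It suffices to show that $\Gm\subset G$. Indeed, then $\cX_v\Gm=\cX_v$. Since $tu\lambda^{-1}=t\lambda^{-1}(\lambda\cdot u)$, the locus of $\bz_v$ is stable under $u\mapsto\lambda\cdot u$, and so its ideal is homogeneous.

Write points of $\Gamma$ as $x^{-1}M$. Give $x$ weight $1$, and give $M_W$ the weight of $W$. Let $P\in\fA$. Clearing denominators, we may assume that $P$ is a polynomial in $x$ and the $M_W$, and that its coefficients take values of the form $\sum_i a_ib_i^{Q^n}$ at $y_n$. Let $P_J$ be its part of highest weight $J$, and fix a large $n$.

Apply Chebotarev's theorem to the compositum of $L$, $\FF_Q$ and the narrow Hilbert class field of $(A,\sgn)$. It gives infinitely many principal primes $\wp A$ which split completely in $L$ and satisfy $\sgn\wp=1$ and $\deg\wp=Nl$, with $l>n+1$. Separating the multiples of $\wp$ gives
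\[ \wp^sS^s_d\equiv S^s_{d-Nl}\pmod\wp\qquad(d<2Nl), \]
where the right side is $0$ for $d<Nl$. Hence $\wp\cdot M_{n+l}\equiv M_n$, and likewise $\wp x_{n+l}\equiv x_n$.

Fix a place of $\oK$ above $\wp$. The residue field of $L$ there is $\FF_{Q^l}$, so $b^{Q^{n+l}}\equiv b^{Q^n}$ for all $b\in L$ integral at this place. Thus, for all but finitely many of these primes,
\[ 0=\wp^JP(y_{n+l},x_{n+l},M_{n+l})\equiv P_J(y_n,x_n,M_n). \]
The right side does not depend on $\wp$, so it is zero. Hence $P_J\in\fA$, and $\fA$ is homogeneous. For $\lambda\in\oK^\times$ and large $n$, the point $\gamma_n\lambda^{-1}=(\lambda x_n)^{-1}(\lambda\cdot M_n)$ therefore lies in the fibre $\gamma_nG$. So $\lambda\in G$. \qed

\subsection{Examples}
Let $A=\Fq[\theta]$ and $v=\theta$. The identity $(\theta-\theta^{q^d})/\ell_d=1/\ell_{d-1}$ gives
\[ (\theta-T)\,Z_A(1;T)=\sum_{d\ge0}\frac{\theta^{q^d}}{\ell_d}\,T^d . \]
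The right side is entire on $\CC_v$. So the continuation is explicit, and $\zeta_A(1)_v=\Li^\star_1(\theta)_v/(\theta-1)$. This agrees with the computation in \cite[\S5.3]{CCM22}.

For an example of genus one, let $A=\FF_2[x,y]/(y^2+y+x^3+x+1)$. Lara Rodr\'iguez and Thakur \cite{LRT} proved that $(x^2+x+1)\zeta_A(1,2)=\zeta_A(3)$. By Theorem~\ref{T:main}, we have $(x^2+x+1)\zeta_A(1,2)_v=\zeta_A(3)_v$ at every finite place $v$.

\end{document}
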